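\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{algo}{Algorithm}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\C}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Forecasting Stochastic Volatility Without a Model for the Latent Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stochastic volatility models are usually fitted after choosing a parametric latent process. We show that, as far as rates of convergence are concerned, this choice is almost unnecessary for forecasting. Let the data follow a hidden Markov model with an unknown state space, an unknown compact transition operator and exponentially decaying memory. If the observation densities on $\R^p$ have $\beta$ derivatives, the optimal predictive distribution can be estimated in total variation at rate $n^{-\beta/(2\beta+p)+\eps}$ for every $\eps>0$. The exponent is the optimal one for independent data. For infinitely smooth densities, a closed-form forecaster has error $n^{-1/2+\eps}$ and takes $n^{1+\eps}$ operations. This covers Student-$t$, log-normal and nonlinear multifactor volatility models with leverage. No rank or identifiability condition is needed. The main step shows that the law of $m$ consecutive observations is stably determined by marginals of length $\delta m$, for every $\delta>0$. We also show that the compactness assumption cannot be dropped.

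\medskip
\noindent{\bf 2020 AMS Subject Classification}. Primary: 62M20. Secondary: 62M05, 62G07.

\medskip
\noindent{\bf Keywords and phrases}: Composite marginals; Hidden Markov models; Minimax rates; Predictive distribution; Robustness; Stochastic volatility.
\end{abstract}

\section{Introduction}

A stochastic volatility (SV) model writes a return as $R_t=\sigma_t\xi_t$, where the innovations $\xi_t$ are independent and $\sigma_t$ is a function of an unobserved Markov chain. In the model of Taylor (1986), $\log\sigma_t$ is a Gaussian autoregression. Many other latent processes have been proposed, often on computational grounds. Sundararajan and Barreto-Souza (2021) take $\sigma_t^{-2}$ to be a gamma autoregression. This gives Student-$t$ marginals and an explicit pairwise density, so composite likelihood can replace simulation methods such as those of Kim et al.\ (1998). Le\'on-Gonz\'alez and Majoni (2023) later obtained an exact likelihood for inverse gamma volatility.

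The case for composite likelihood is that short marginals are cheap to use and protect against misspecification. For forecasting, this protection is incomplete. The optimal forecast depends on the whole past, and the passage from pairs to the whole past rests on the assumed latent process. Can short marginals give a fast and accurate forecast when the latent process is not specified at all?

One could first estimate the latent process nonparametrically. That is a deconvolution problem, and under finite smoothness its rates are logarithmic (Fan, 1991; van Es et al., 2003; Lacour, 2008). For independent data it is known that a mixture density can be estimated much faster than its mixing law (Ghosal and van der Vaart, 2001). Dependence creates a new obstacle. If memory decays like $e^{-ct}$, a forecast with accuracy $n^{-1/2}$ uses about $m=(\log n)/(2c)$ past values. Direct estimation of an $m$-dimensional law costs a factor $C^m$, even on a finite alphabet. This is a power of $n$, and a large one when volatility is persistent.

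Fast rates are known for finitely many hidden states. Hsu et al.\ (2012), Kandasamy et al.\ (2016) and De Castro et al.\ (2016) obtain them under rank conditions; see also Fanizza et al.\ (2023). Han et al.\ (2024) obtain the optimal Kullback--Leibler risk without rank or mixing conditions, in time $n^{O(k^2)}$ for $k$ states and a fixed alphabet. These bounds give nothing when there are infinitely many states. Sharan et al.\ (2018) bound the cost of truncating the past, with a sample size exponential in the window length. Park and Tu (2026) extend the truncation bounds to continuous states and leave the sample complexity open.

We answer the question above under exponential decay of memory. Our contributions are the following.
\begin{itemize}
\item For every hidden Markov model with a compact transition operator, the law of a long block is, up to a superexponentially small error, a well-conditioned linear image of the law of a much shorter block (Theorem \ref{t:ext}).
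\item The predictive distribution can therefore be estimated with the rate exponent of density estimation from independent data (Theorem \ref{t:rate}). The exponent does not depend on the dimension, smoothness or persistence of the latent process.
\item For smooth observation densities or a finite alphabet, a ridge regression on short blocks attains the rate $n^{-1/2+\eps}$ in time $n^{1+\eps}$ (Theorem \ref{t:fast}).
\item The exponents are optimal. Without compactness, exponential decay of memory is compatible with arbitrarily slow polynomial rates (Proposition \ref{p:lower}).
\end{itemize}
To our knowledge, these are the first rates with optimal exponent for forecasting over hidden Markov models with an unspecified infinite state space.

Section \ref{s:model} introduces the models and the structural theorem. Section \ref{s:inf} constructs the forecasters, and Section \ref{s:lower} gives lower bounds. Section \ref{s:sv} applies the results to SV models, and Section \ref{s:end} concludes. All proofs are in the Appendix.

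\section{A general latent Markov model}\label{s:model}

We write $\|\mu\|$ for the total mass of $|\mu|$. If $\mu$ has a latent coordinate $x$ and $V$ is a function of $x$, then $\|\mu\|_V=\int V\,d|\mu|$. A signed kernel $A$ has norm $\|A\|=\sup_\omega\|A(\omega,\cdot)\|$. In the product $\mu A$, the kernel acts on the observed coordinates only.

\begin{definition}
A latent Markov model is a stationary process $(X_t,Y_t)_{t\in\mathbb Z}$ on standard Borel spaces $\X$ and $\Y$ such that, given the past, $(Y_t,X_t)$ has law $K(X_{t-1};dy,dx')$. Only $Y$ is observed. We denote by $\pi$ the law of $X_0$, by $P^m$ the law of $Y_{1:m}$, by $P_x^m$ its conditional law given $X_0=x$, and by $\Pi^m$ the joint law of $(Y_{-m+1:0},X_0)$.
\end{definition}

We use three assumptions, with constants $M,M_\beta\ge1$ and $c,\theta>0$. Here $KV(x)=\int V(x')K(x;dy,dx')$.

\begin{description}
\item[(A1) Compactness.] There is a measurable $V:\X\to[1,\infty)$ with $\pi(V)\le M$ and $KV\le V+M$. For each $\eta>0$, the space $\X$ has a measurable partition into at most $\kappa(\eta)<\infty$ cells such that
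\[
\left\|\frac{K(x;\cdot)}{V(x)}-\frac{K(\tilde x;\cdot)}{V(\tilde x)}\right\|_V\le\eta
\quad\text{for $x,\tilde x$ in the same cell.}
\]
\item[(A2) Decay of memory.] For $t\ge1$, the joint law of $Y_{-\infty:0}$ and $Y_{t:\infty}$ is within $Me^{-ct}$ of the product of its marginals, and
\[
E\big\|P(Y_1\in\cdot\mid Y_{-\infty:0})-P(Y_1\in\cdot\mid Y_{-t+1:0})\big\|\le Me^{-ct}.
\]
\item[(A3$_\beta$) Smooth observations.] We have $\Y=S\times\R^p$, with $S$ finite and $p\ge0$. The kernel has a density $k(x,y,x')$ with respect to the natural measure $dy$ and some $\sigma$-finite measure $dx'$. For the integer $\beta\ge1$, it is $\beta$ times continuously differentiable in $y$, and
\[
\int|\partial_y^\alpha k(x,y,x')|\,V(x')\,dx'\le M_\beta e^{-\theta|y|}V(x),\qquad|\alpha|\le\beta .
\]
Derivatives and $|y|$ refer to the component in $\R^p$.
\end{description}

\begin{remark}
The partition condition says that $K$ is a compact operator in the supremum norm weighted by $V$. All models with $k$ hidden states satisfy (A1) with $V=1$ and $\kappa\equiv k$. For a finite alphabet ($p=0$), (A3$_\beta$) follows from (A1). Nothing requires the observations to identify the latent state or its law.
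\end{remark}

Throughout, $C$ depends only on the constants in the assumptions, including $\kappa(\cdot)$, $|S|$ and $p$, and on the fixed parameters of the statement at hand. In particular, the bounds are uniform over state spaces.

\begin{theorem}\label{t:ext}
Assume (A1), and let $\delta,a>0$. For all integers $m\ge1$ and $L\ge\delta m$, there are signed kernels $F$ and $B$ from $\Y^L$ to $\Y^m$, of norm at most $Ce^{\delta m}$, such that
\[
\|P_x^m-P_x^LF\|\le Ce^{-am}V(x)\quad\text{for all }x,
\qquad
\|\Pi^m-\Pi^LB\|_V\le Ce^{-am}.
\]
The constant $C$ depends only on $\delta,a,M$ and $\kappa(\cdot)$.
\end{theorem}

Thus a short future can stand in for a long future, and a short past for a long past. It matters that $\delta$ can be arbitrarily small while $a$ is arbitrarily large. One consequence is a robustness guarantee for fitting block marginals.

\begin{corollary}\label{c:stab}
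If two models on the same observation space satisfy (A1), then for all $\delta,a>0$ and $m\ge1$,
\[
\|P^m-\widetilde P^m\|\le Ce^{\delta m}\,\|P^{\lceil\delta m\rceil}-\widetilde P^{\lceil\delta m\rceil}\|+Ce^{-am}.
\]
\end{corollary}

\begin{remark}
A function of a finite Markov chain is determined by a finite marginal (Blackwell and Koopmans, 1957). Corollary \ref{c:stab} is a stable counterpart for general state spaces. Our proof is inspired by the superlinear convergence of Krylov methods for compact operators (Winther, 1980). In place of orthogonality it uses the compactness of experiments with a finite parameter set (Le Cam, 1986).
\end{remark}

\section{Composite marginal inference}\label{s:inf}

A forecaster $\widehat q$ is a probability law computed from $Y_{1:n}$. Its risk is
\[
\mathcal R_n(\widehat q)=E\big\|\widehat q-P(Y_{n+1}\in\cdot\mid Y_{-\infty:n})\big\|.
\]
The benchmark knows both the model and the infinite past. We take $n$ large throughout.

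From the first third of the sample we extract $N=\lfloor n/(10\log^2n)\rfloor$ training blocks. They have a common length of at most $\log^2n$ and are separated by gaps of at least $\log^2n$. Averages over these blocks are denoted by $\widehat E$. We use them to build a possibly signed estimate $\widehat f$ of the density of $P^m$, and then set
\begin{equation}\label{e:fore}
\widehat q(dy)\ \propto\ \max\{\widehat f(Y_{n-m+2:n},y),0\}\,dy .
\end{equation}
A fixed density is used if this cannot be normalized.

We need the piecewise polynomial basis of Alpert (1993), of order $\beta$, on each copy of $\R^p$. For each unit cube, take an orthogonal basis of the polynomials of degree less than $\beta$ on it. For each dyadic cube of side $2^{-i}$, $i\ge0$, add an orthogonal basis of the functions on it that are such polynomials on each child cube and are orthogonal to all such polynomials. Choose these as translates and dilates of finitely many functions. Call them $\psi_j$, normalize by $\|\psi_j\|_1=1$, and put $\varphi_j=\psi_j/\|\psi_j\|_2^2$. If the cube of $j$ has side $2^{-i}$ and center $y_j$, put
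\[
b_j=2^{-ip}e^{-\theta|y_j|},\qquad a_j=2^{-i\beta}b_j .
\]
For $p=0$, use the indicators of points and $a_j=b_j=1$. For $\bj=(j_1,\ldots,j_l)$, let $\psi_\bj,\varphi_\bj$ be the tensor products on $\Y^l$, and let $a_\bj,b_\bj$ be the products of the weights. Thresholding these weights gives the usual hyperbolic cross approximations.

\subsection{Extension by a convex program}

Fix $\tau,a>0$ and an integer $J\ge3$. Let $\widehat P$ be any finite signed measure estimating $P^{3\ell}$, and let $\widehat P_2$ be its marginal on the first $2\ell$ coordinates. For a kernel $A$ from $\Y^\ell$ to $\Y^{2\ell}$, let $\mu*A$ be the result of applying $A$ to the last $\ell$ coordinates of $\mu$. Choose $\widehat A$ that solves, to within $e^{-a\ell}$, the convex program
\begin{equation}\label{e:prog}
\text{minimize }\ \|\widehat P-\widehat P_2*A\|\quad\text{subject to}\quad\|A\|\le\Lambda:=e^{\tau\ell/J}.
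\end{equation}
Define $\widehat P_{j+1}=\widehat P_j*\widehat A$ for $j\ge2$. No latent model is fitted at any stage.

\begin{theorem}\label{t:box}
Under (A1), for every $\ell\ge1$ and every $\widehat P$,
\[
\|\widehat P_J-P^{J\ell}\|\le Ce^{\tau\ell}\big(\|\widehat P-P^{3\ell}\|+e^{-a\ell}\big).
\]
\end{theorem}

We apply this with $\ell=\lceil\delta\log n\rceil$, $\tau=1$, $a=1/\delta$ and the finite sum
\begin{equation}\label{e:proj}
\widehat P(dy)=\sum_{\bj:\ a_\bj^2\ge b_\bj/N}(\widehat E\varphi_\bj)\,\psi_\bj(y)\,dy\qquad\text{on }\Y^{3\ell}.
\end{equation}
In (\ref{e:fore}) we take $m=J\ell$ and let $\widehat f$ be the density of the absolutely continuous part of $\widehat P_J$.

\begin{theorem}\label{t:rate}
Assume (A1), (A2) and (A3$_\beta$).

\noindent(i) For every $\eps>0$, there are $\delta$ and $J$ for which this forecaster satisfies
\[
\mathcal R_n(\widehat q)\le Cn^{-\beta/(2\beta+p)+\eps}.
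\]
(ii) There is a single forecaster, depending only on $S$ and $p$, that satisfies this bound for all $\eps$, all $\beta$ and all values of the constants in the assumptions.
\end{theorem}

\subsection{A closed-form algorithm}

For smooth densities, ridge regression can replace (\ref{e:prog}). The \emph{dictionary} of order $\beta$ and length $l$ is the set of $\bj=(j_1,\ldots,j_l)$ with $a_\bj\ge n^{-2}$.

\begin{algo}\label{alg}
The inputs are two dictionaries, of lengths $\ell$ and $L$ and possibly different orders, an integer $J$, and $\lambda>0$.
\begin{enumerate}
\item Split each training block as $(U^-,W,U^+)$, with lengths $L,\ell,L$. Let $\Phi$ be the column vector consisting of the constant $1$, followed by the $\varphi_\bj$ in the dictionary of length $L$.
\item Summing over the dictionary of length $\ell$, compute
\[
\widehat H=\widehat E[\Phi(U^-)\Phi(U^+)^\top],\qquad
\widehat H(w)=\sum_\bj\psi_\bj(w)\,\widehat E[\Phi(U^-)\varphi_\bj(W)\Phi(U^+)^\top].
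\]
\item Put $\widehat A(w)=(\widehat H^\top\widehat H+\lambda^2I)^{-1}\widehat H^\top\widehat H(w)$.
\item With $e_1$ the first coordinate vector, return (\ref{e:fore}) for $m=J\ell$ and
\[
\widehat f(w_1,\ldots,w_J)=e_1^\top\widehat H\,\widehat A(w_1)\cdots\widehat A(w_J)\,e_1 .
\]
\end{enumerate}
\end{algo}

\begin{theorem}\label{t:fast}
Assume (A1), (A2), and (A3$_\beta$) for every $\beta$. For every $\eps>0$, the inputs of Algorithm \ref{alg} can be chosen so that
\[
\mathcal R_n(\widehat q)\le Cn^{-1/2+\eps},
\]
and the piecewise polynomial $y\mapsto\widehat f(Y_{n-m+2:n},y)$ is computed in $O(n^{1+\eps})$ arithmetic operations. The inputs do not depend on $\X$ or $\kappa(\cdot)$.
\end{theorem}

\begin{remark}
The matrix product in Step 4 is an observable operator model (Jaeger, 2000; Hsu et al., 2012). Regularized and convex versions appear in Song et al.\ (2010) and Balle et al.\ (2012). The new point is the guarantee with infinite rank and no lower bound on any singular value. It comes from treating a whole block as one symbol, so that only a fixed number $J$ of matrices are multiplied, and from controlling each factor by Theorem \ref{t:ext}.
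\end{remark}

\section{Lower bounds}\label{s:lower}

\begin{proposition}\label{p:lower}
(i) For $p\ge1$ and $M_\beta$ large enough, the minimax risk under (A1), (A2) and (A3$_\beta$) is at least a positive multiple of $n^{-\beta/(2\beta+p)}$. For independent Gaussian returns with unknown variance, it is at least a positive multiple of $n^{-1/2}$.

\noindent(ii) For every $a>0$, there is a class of binary latent Markov models that satisfies (A2) and (A3$_\beta$), with $V=1$ and common constants, and whose minimax risk is at least $\frac12(16n)^{-a}$ for all large $n$.
\end{proposition}

The class in (ii) lacks only a common bound $\kappa(\cdot)$. Decay of memory alone therefore cannot give our rates.

\section{Application to volatility forecasting}\label{s:sv}

A single moment inequality implies (A1) and (A2). The forgetting part adapts the pairing argument of Kleptsyna and Veretennikov (2008) and Douc et al.\ (2009).

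\begin{proposition}\label{p:crit}
Let $\X\subset\R^d$ be open, let $\Y=S\times\R^p$, and let $K$ have a positive continuous density with respect to $dy$ and Lebesgue measure on $\X$. Suppose that $V\ge1$ is continuous with compact sublevel sets and that, for some $\theta\in(0,1)$,
\begin{equation}\label{e:drift}
\int e^{\theta|y|}V(x')^{1+\theta}K(x;dy,dx')\le MV(x)^{1-\theta}.
\end{equation}
Then there is a unique stationary version, and it satisfies (A1) and (A2).
\end{proposition}

For returns we put $Y_t=(\operatorname{sign}R_t,\log|R_t|)$. This change of variables preserves total variation. Consider two families.
\begin{itemize}
\item[(a)] The centered Student-$t$ process of Sundararajan and Barreto-Souza (2021). Here $R_t=\sigma Z_t^{-1/2}\xi_t$, with standard normal $\xi_t$ independent of $Z$. Given $Z_{t-1}=z$, the variable $Z_t$ is gamma with rate $\alpha=\nu/\{2(1-\rho)\}$ and shape $\nu/2+\mathrm{Poisson}(\alpha\rho z)$. All $\sigma,\nu>0$ and $\rho\in(0,1)$ are allowed.
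\item[(b)] The models $R_t=e^{h(X_{t-1})}\xi_t$, $X_t=g(X_{t-1})+\xi_t'$ on $\R^d$. The pairs $(\xi_t,\xi_t')$ are i.i.d., centered and nondegenerate Gaussian, with $\operatorname{Var}\xi_t=1$. The functions $g,h$ are continuous, and in some norm $|g(x)|\le\rho|x|+C$ with $\rho<1$, and $|h(x)|\le C(1+|x|)$. This includes log-normal and multifactor SV models with leverage.
\end{itemize}

\begin{corollary}\label{c:sv}
(i) Every model in (a) or (b) satisfies the assumptions of Theorem \ref{t:fast}. Hence its predictive law can be estimated at rate $n^{-1/2+\eps}$ without specifying the family, $d$, $g$ or $h$. The optimal log-volatility forecast $E(\log\sigma_{n+1}\mid R_{-\infty:n})$ can be estimated at the same rate in mean absolute error.

\noindent(ii) Suppose instead that the $\xi_t$ are independent of the latent process and have an unknown law. If $(\operatorname{sign}\xi_t,\log|\xi_t|)$ has a positive density whose derivatives of orders $0,\ldots,\beta$ are continuous and decay exponentially, then the predictive law can be estimated at rate $n^{-\beta/(2\beta+1)+\eps}$.
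\end{corollary}

Total variation controls the conditional coverage error of all prediction intervals and Value-at-Risk levels simultaneously. The returns need not have a finite mean.

\section{Conclusions and outlook}\label{s:end}

For compact latent dynamics with exponentially decaying memory, marginals of length $\delta\log n$ suffice for forecasting with the optimal rate exponent. A correct parametric specification of the volatility can improve the rate by at most a factor $n^{o(1)}$.

These are asymptotic results. The constant in Theorem \ref{t:ext} comes from a pigeonhole argument and is very large, and we have not studied finite-sample performance. We have not determined the best subpolynomial factor, and for finite $\beta$ we make no claim about the time needed to solve (\ref{e:prog}). Regression means and Kullback--Leibler loss are natural next steps.

\section*{Appendix}

We begin with a version of Le Cam's compactness theorem for signed measures.

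\begin{lemma}\label{l:lecam}
Given $k$, $K_0$ and $\eta>0$, there is $N_0$ with the following property. Let $\mu^{(0)},\ldots,\mu^{(N_0)}$ be $k$-tuples of signed measures, each tuple on its own space, with $\sum_i\|\mu_i^{(s)}\|\le K_0$. Then there are $s<t$ and a kernel $A$ with $\|A\|\le1$ and $\sum_i\|\mu_i^{(s)}A-\mu_i^{(t)}\|\le\eta$.
\end{lemma}

\begin{proof}
Partition the unit sphere of $\ell_1^k$ into finitely many Borel pieces of diameter at most $\eta/(2K_0)$. For a tuple $\mu$, let $\lambda=\sum_i|\mu_i|$, and let $\Omega_r$ be the set where the vector $d\mu/d\lambda$ lies in piece $r$. The vectors $(\lambda(\Omega_r))_r$ lie in a fixed bounded subset of a finite-dimensional space. So, for $N_0$ large, two tuples $\mu=\mu^{(s)}$ and $\mu'=\mu^{(t)}$ satisfy $\sum_r|\lambda(\Omega_r)-\lambda'(\Omega_r')|\le\eta/2$. For $\omega\in\Omega_r$, let $A(\omega,\cdot)$ be the normalized restriction of $\lambda'$ to $\Omega'_r$, or zero if that set is null. The error on $\Omega'_r$ is at most $|\lambda(\Omega_r)-\lambda'(\Omega'_r)|+\lambda'(\Omega'_r)\eta/(2K_0)$. Now sum over $r$.
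\end{proof}

\noindent{\bf Proof of Theorem \ref{t:ext}.}
\emph{Step 1: a common setting.} Below, $\Omega$ ranges over the spaces $\Y^i$, $i\ge0$. For each of the two assertions we define normed spaces of objects over $\Omega$, and a linear map $T$ that adds one observed coordinate.

For the first assertion, an object is a signed kernel $G((y,x),d\omega)$, with norm $\sup_{y,x}\|G((y,x),\cdot)\|/V(x)$. Let $KG(x;\cdot)=\int K(x;dy',dx')G((y',x'),\cdot)$ and
\[
TG((y,x),\cdot)=\delta_y\otimes KG(x;\cdot).
\]
Let $G_0=1$ on the one-point space and $G_l=T^lG_0$. Then $KG_l(x;\cdot)=P^l_x$.

For the second assertion, an object is a signed measure $G(d\omega,dx)$ with norm $\|G\|_V$, and
\[
TG(d\omega,dy,dx')=\int G(d\omega,dx)K(x;dy,dx').
\]
Let $G_0=\pi$. Then $G_l=T^lG_0=\Pi^l$.

In both cases $\|GA\|\le\|G\|\|A\|$ for kernels $A$. Also $T(GA)=(TG)A'$, where $A'$ applies $A$ and retains the new coordinate, so $\|A'\|=\|A\|$. Finally, $G_l$ is obtained from $G_{l+1}$ by deleting a coordinate.

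For every $\eta>0$ there are finitely many bounded linear maps $r_i$, from objects over $\Omega$ to signed measures on $\Omega$, such that
\begin{equation}\label{e:comp}
r_i(GA)=(r_iG)A,\qquad\|TG\|\le\eta\|G\|+\sum_i\|r_iG\|.
\end{equation}
Indeed, choose a point $x_i$ in each cell $\X_i$ of (A1). Replacing $K(x;\cdot)$ by $V(x)K(x_i;\cdot)/V(x_i)$ on $\X_i$ changes $TG$ by at most $\eta\|G\|$. Since $KV\le(1+M)V$, we may take $r_iG=KG(x_i;\cdot)/V(x_i)$ in the first case, and $r_iG=(1+M)\int_{\X_i}V(x)G(\cdot,dx)$ in the second.

Put $\gamma=\delta/2$ and replace $V$ in the norms by $V'=V+M/\gamma$. As $KV'\le(1+\gamma)V'$, the map $T_0=e^{-\gamma}T$ is now a contraction. The old and new norms are equivalent within a factor $1+M/\gamma$. Hence (\ref{e:comp}) holds for $T_0$ in the new norms, after refining the partition and rescaling the $r_i$. The number and norms of the $r_i$ are bounded in terms of $\eta,\delta,M,\kappa$.

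\emph{Step 2: all but boundedly many steps add little.} Fix $\eta\in(0,1/3)$ and define
\[
\C_l(\Omega)=\{G_lA:\ A\text{ a kernel from }\Y^l\text{ to }\Omega,\ \|A\|\le\eta^{-l},\ \|G_lA\|\le1\}.
\]
These sets are convex and symmetric, increase with $l$, and are preserved by kernels of norm at most one. Suppressing $\Omega$, we also have $T_0\C_l\subset\C_{l+1}$.

Call $l\ge1$ \emph{good} if, for every $\Omega$ and $G\in\C_l(\Omega)$, some $G'\in\C_{l-1}(\Omega)$ satisfies $\sum_i\|r_i(G-G')\|\le\eta$. All other indices, including $0$, are \emph{bad}. Suppose that $1\le l_0<\cdots<l_{N_0}$ are bad, with witnesses $G^{(s)}\in\C_{l_s}$. Lemma \ref{l:lecam}, applied to the tuples $(r_iG^{(s)})_i$, gives $s<t$ and $\|A\|\le1$ with $\sum_i\|r_i(G^{(s)}A-G^{(t)})\|\le\eta$. But $G^{(s)}A\in\C_{l_s}\subset\C_{l_t-1}$, which contradicts the choice of $G^{(t)}$. So there are at most $N_1=N_0+1$ bad indices.

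Let $l$ be good and $G\in\C_l$, and choose $G'$ as above. Then $T_0G'\in\C_l$. By (\ref{e:comp}), $\|T_0(G-G')\|\le3\eta$. Moreover, $T_0(G-G')=G_{l+1}A$ for a kernel with $\|A\|\le2\eta^{-l}\le3\eta\cdot\eta^{-l-1}$. Thus $T_0(G-G')\in3\eta\,\C_{l+1}$. For every $l$, therefore,
\begin{equation}\label{e:step}
T_0\C_l\subset\C_l+s_l\,\C_{l+1},\qquad
s_l=\begin{cases}3\eta,&l\text{ good},\\1,&l\text{ bad}.\end{cases}
\end{equation}

\emph{Step 3: iteration.} With $c_0=M+M/\gamma$ we have $G_0\in c_0\C_0$. By (\ref{e:step}), convexity and Pascal's rule,
\[
G_m\in c_0e^{\gamma m}\sum_{l=0}^m\binom ml s_0\cdots s_{l-1}\,\C_l
\ \subset\ c_0(3\eta)^{-N_1}e^{\gamma m}\sum_{l=0}^m\binom ml(3\eta)^l\,\C_l .
\]
Choose $0<\delta'\le\min(\delta,1)$ with $\delta'\log(3e/\delta')\le\delta/2$. Since $\delta'm\le L$, the terms with $l\le\delta'm$ sum to $G_LA$ for a kernel $A$ with
\[
\|A\|\le Ce^{\gamma m}\sum_{l\le\delta'm}\binom ml3^l\le Ce^{\gamma m}(3e/\delta')^{\delta'm}\le Ce^{\delta m}.
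\]
Here the powers $\eta^l$ have cancelled, so $\eta$ affects only $C$. The remaining terms have total norm at most $C\{2e^\gamma(3\eta)^{\delta'}\}^m$. Choose $\eta$ so that the expression in braces is at most $e^{-a}$. Then $\|G_m-G_LA\|\le Ce^{-am}$. Returning to the weight $V$, and applying $K$ in the first case, gives both assertions. \hfill$\square$

\bigskip
\noindent{\bf Proof of Corollary \ref{c:stab}.}
The disjoint union of the two latent spaces, with stationary law $(\pi+\tilde\pi)/2$, satisfies (A1) with the numbers of cells added. Integrate the first bound of Theorem \ref{t:ext} against $\pi-\tilde\pi$. \hfill$\square$

\bigskip
\noindent{\bf Proof of Theorem \ref{t:box}.}
Let $\Delta=\|\widehat P-P^{3\ell}\|$. Bounded values of $\ell$ are covered by enlarging $C$, since $\|\widehat P_J\|\le\Lambda^J(1+\Delta)$. For large $\ell$, Theorem \ref{t:ext} gives kernels $F,B_1,\ldots,B_J$ of norm at most $\Lambda$ with
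\[
\|P_x^{2\ell}-P_x^\ell F\|\le e^{-a\ell}V(x),\qquad\|\Pi^{j\ell}-\Pi^\ell B_j\|_V\le e^{-a\ell}.
\]
By the Markov property, for any kernel $A$,
\[
D_j(A):=P^{(j+2)\ell}-P^{(j+1)\ell}*A=\int\Pi^{j\ell}(\cdot,dx)\otimes(P_x^{2\ell}-P_x^\ell A).
\]
Thus $\|D_1(F)\|\le Me^{-a\ell}$. Since $F$ is feasible in (\ref{e:prog}),
\[
\|D_1(\widehat A)\|\le2(1+\Lambda)\Delta+(1+M)e^{-a\ell}.
\]
Replacing $\Pi^{j\ell}$ by $\Pi^\ell B_j$ gives
\[
\|D_j(\widehat A)\|\le\Lambda\|D_1(\widehat A)\|+(1+\Lambda)e^{-a\ell}\le C\Lambda^2(\Delta+e^{-a\ell}).
\]
The errors $d_j=\|\widehat P_j-P^{j\ell}\|$ satisfy $d_2\le\Delta$ and $d_{j+1}\le\Lambda d_j+\|D_{j-1}(\widehat A)\|$. Hence $d_J\le C\Lambda^J(\Delta+e^{-a\ell})$. \hfill$\square$

\bigskip
The statistical results require two more lemmas.

\begin{lemma}\label{l:basis}
Assume (A3$_\beta$) and $\pi(V)\le M$. There is $C_0\ge1$ such that, for every $\bj$ of length $l$, we have $|\varphi_\bj|\le C_0^l$ and
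\begin{equation}\label{e:coef}
\big\|E_x[\varphi_\bj(Y_{1:l});X_l\in\cdot\,]\big\|_V\le C_0^la_\bj V(x),\qquad
E_x\varphi_\bj(Y_{1:l})^2\le C_0^lb_\bj V(x).
\end{equation}
(i) For $0<\gamma<\beta/(2\beta+p)$, the estimator (\ref{e:proj}) based on $N$ independent blocks of length $l$ has expected error at most $C^lN^{-\gamma}$.

\noindent(ii) Suppose (A3$_\beta$) holds for all $\beta$. For every $\zeta>0$, there are an order $\beta$ and $\delta>0$ such that the dictionary $\mathcal I$ of length $l=\lceil\delta\log n\rceil$ satisfies
\[
|\mathcal I|\le Cn^\zeta,\qquad C_0^l\le Cn^\zeta,\qquad\sum_{\bj\notin\mathcal I}C_0^la_\bj\le Cn^{\zeta-1}.
\]
We call this a $\zeta$-dictionary.
\end{lemma}

\begin{proof}
The $\varphi_j$ are uniformly bounded. Subtract from $k$ its Taylor polynomial in $y$ of degree $\beta-1$ at $y_j$, and use the integral form of the remainder. The vanishing moments and (A3$_\beta$) give
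\[
\int\Big|\int\varphi_j(y)k(x,y,x')\,dy\Big|V(x')\,dx'\le C_0a_jV(x).
\]
For the polynomials on unit cubes, use the case $\alpha=0$ of (A3$_\beta$) directly. That case also gives the same bound with $\varphi_j^2$ and $b_j$. Iteration proves (\ref{e:coef}).

For $u>0$ and $v\ge0$, the functions at level $i$ contribute at most $C2^{i\{p(1-u-v)-\beta u\}}$ to $\sum_ja_j^ub_j^v$. Therefore
\begin{equation}\label{e:sum}
\sum_\bj a_\bj^ub_\bj^v\le C^l\qquad\text{if }\beta u>p(1-u-v).
\end{equation}
In particular, the expansions of $P_x^l$ and $\Pi^l$ in the $\psi_\bj$ converge absolutely in norm. They converge to these measures because the $\varphi_j$ span the indicators of dyadic cubes.

The expected error in (i) is at most
\[
MC_0^l\sum_\bj\min\{a_\bj,(b_\bj/N)^{1/2}\}\le MC_0^lN^{-\gamma}\sum_\bj a_\bj^{1-2\gamma}b_\bj^\gamma,
\]
and (\ref{e:sum}) applies. For (ii), take $u=\min(\zeta/4,1/2)$ and $\beta>p/u$. By (\ref{e:sum}) with $v=0$, we have $|\mathcal I|\le C^ln^{2u}$ and $\sum_{\bj\notin\mathcal I}a_\bj\le C^l/n$. Now take $\delta$ small.
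\end{proof}

\begin{lemma}\label{l:fore}
Assume (A2), and let $P^m$ have density $f$, where $1+c^{-1}\log n\le m\le\log^2n$. Then (\ref{e:fore}) satisfies
\[
\mathcal R_n(\widehat q)\le2E\min(1,\|\widehat f-f\|_1)+C/n,
\]
where the expectation is computed for independent training blocks.
\end{lemma}

\begin{proof}
Replacing the infinite past by the last $m-1$ observations costs at most $M/n$. The training blocks and this last window are jointly within $NMe^{-c\log^2n}\le C/n$ of independent copies, and the loss is at most $2$. For a window $z$ with marginal density $f(z)$, normalization and the triangle inequality give
\[
\|f(z)\widehat q(\cdot\mid z)-f(z,\cdot)\|_1\le2\|\widehat f(z,\cdot)^+-f(z,\cdot)\|_1\le2\|\widehat f(z,\cdot)-f(z,\cdot)\|_1 .
\]
Integrate over $z$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:rate}.}
(i) Round the coefficients of (\ref{e:proj}) to a rational grid, with total error at most $1/n$. There are then countably many possible inputs, so any choice of $\widehat A$ is measurable. Take $J=3+\lceil1/(c\delta)\rceil$. Discarding a singular part cannot increase the distance to an absolutely continuous measure. Theorem \ref{t:box} and Lemmas \ref{l:basis}(i) and \ref{l:fore} give
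\[
\mathcal R_n(\widehat q)\le Ce^\ell(C_1^{3\ell}N^{-\gamma}+n^{-1}),
\]
where $C_1$ does not depend on $\delta$ or $J$. Choose $\gamma$ within $\eps/3$ of $\beta/(2\beta+p)$, and then $\delta$ with $\delta(1+3\log C_1)\le\eps/3$.

(ii) We use minimum distance selection (Devroye and Lugosi, 2001). The forecaster in (i) depends only on $(\beta,\theta,\delta,J)$, and $\theta,\delta$ may be taken rational. Enumerate these tuples. Among the first $\lceil\log n\rceil$, keep those with $J\ell\le\log^2n$, and let $q_h$ be the resulting conditional densities. Take $N$ separated validation blocks of length $\lfloor\log^2n\rfloor$ from the middle third of the sample. As in Lemma \ref{l:fore}, all blocks may be treated as independent.

Let $\mu$ be the law of a validation block, and let $\mu_h$ be its law when the last coordinate is redrawn from $q_h$. For each set $E_{ik}=\{q_i>q_k\}$, estimate $\mu_h(E_{ik})-\mu(E_{ik})$ by the validation average of $q_h(E_{ik}\mid\text{past})-1_{E_{ik}}$. By Hoeffding's inequality, the largest estimation error $\Delta$ satisfies $E\Delta\le C(\log n/N)^{1/2}$. Let $T_h$ be the largest absolute estimate for $h$, and let $\hat h$ minimize $T_h$. Then
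\[
\|\mu_{\hat h}-\mu_h\|=2|\mu_{\hat h}(E_{\hat hh})-\mu_h(E_{\hat hh})|\le4T_h+4\Delta\le2\|\mu_h-\mu\|+8\Delta .
\]
So the selected risk is at most three times that of any candidate, plus $Cn^{-1/2}\log^{3/2}n$. Every fixed tuple is eventually a candidate. \hfill$\square$

\bigskip
\noindent{\bf Proof of Theorem \ref{t:fast}.}
The order of the choices matters. First take an $(\eps/4)$-dictionary, of length $\ell=\lceil\delta_1\log n\rceil$, and put $J=3+\lceil1/(c\delta_1)\rceil$ and $\lambda=n^{-1/2+3\eps/4}$. Then take a $\zeta$-dictionary, of length $L=\lceil\delta_2\log n\rceil$. We write $u\preceq v$ if $u\le Cn^{c'\zeta}v$ with $c'$ depending only on $J$, and we choose $\zeta$ at the end. The dimension of $\Phi$ and $\sup|\Phi|$ are both $\preceq1$. Here $|\cdot|$ is the Euclidean or Frobenius norm.

Let $\Psi(x)=E_x\Phi(Y_{1:L})^\top$, and let $\Psi(x,w)$ be the density of $E_x[\Phi(Y_{\ell+1:\ell+L})^\top;Y_{1:\ell}\in dw]$. Put $\Gamma(dx)=E[\Phi(Y_{-L+1:0});X_0\in dx]$. The population matrices are
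\[
H=\int\Gamma(dx)\Psi(x),\qquad H(w)=\int\Gamma(dx)\Psi(x,w).
\]

\emph{Sampling error.} Treat the training blocks as independent. Step 2 of the algorithm uses $\preceq n^{\eps/4}$ averages of variables bounded by $\preceq n^{\eps/4}$. By (\ref{e:coef}), the omitted terms of $H(w)$ have integrated norm $\preceq n^{\eps/4-1}$. Hoeffding's inequality therefore gives, with probability at least $1-C/n$,
\begin{equation}\label{e:samp}
|\widehat H-H|+\int|\widehat H(w)-H(w)|\,dw\preceq\lambda .
\end{equation}
We fix training data for which this holds.

\emph{The regression.} Since $\ell$ and $L$ are of exact order $\log n$, Theorem \ref{t:ext} gives a kernel $F$ from $\Y^L$ to $\Y^{\ell+L}$ and kernels $B_i$ from $\Y^L$ to $\Y^{i\ell}$, $1\le i<J$, with norms $\preceq1$ and errors $O(1/n)$. Define a matrix $A(w)$ as follows. Its first row is zero. Row $\bj$ is the density of the absolutely continuous part of $\int_u(\psi_\bj F)(dw,du)\Phi(u)^\top$. The expansion of $P_x^L$, restricted to the dictionary, has error $\preceq V(x)/n$. Hence
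\[
\int|A(w)|\,dw\preceq1,\qquad\int|\Psi(x,w)-\Psi(x)A(w)|\,dw\preceq V(x)/n .
\]
Integrating against $\Gamma$ and using (\ref{e:samp}) gives $\int|\widehat H(w)-\widehat HA(w)|\,dw\preceq\lambda$. For each $w$, the matrix $\widehat A(w)$ minimizes $|\widehat H(w)-\widehat HA|^2+\lambda^2|A|^2$ over $A$. Compare with $A(w)$, take square roots, integrate, and use (\ref{e:samp}) again. This gives
\begin{equation}\label{e:ridge}
\int|\widehat A(w)|\,dw\preceq1,\qquad\int|H(w)-H\widehat A(w)|\,dw\preceq\lambda .
\end{equation}

\emph{Long pasts.} Put $\Xi(x,w)=\Psi(x,w)-\Psi(x)\widehat A(w)$, so that $\sup_x\int|\Xi(x,w)|\,dw\preceq1$. Let $f_i$ be the row-vector density of $E[\Phi(Y_{i\ell+1:i\ell+L})^\top;Y_{1:i\ell}\in\cdot\,]$. By the Markov property, $f_{i+1}-f_i\widehat A$ is the density of $\int_x\Pi^{i\ell}(\cdot,dx)\,\Xi(x,w)\,dw$. For $i\ge1$, Theorem \ref{t:ext} and Lemma \ref{l:basis} give
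\[
\Big\|\Pi^{i\ell}-\sum_\bj(\psi_\bj B_i)\otimes\Gamma_\bj\Big\|_V\preceq1/n,
\]
where the sum is over the dictionary of length $L$. Now $\int\Gamma_\bj(dx)\Xi(x,w)$ is row $\bj$ of $H(w)-H\widehat A(w)$. So (\ref{e:ridge}) gives $\|f_{i+1}-f_i\widehat A\|_1\preceq\lambda$. For $i=0$ the same bound follows from the first row.

Let $\widehat f_0=e_1^\top\widehat H$ and $\widehat f_{i+1}=\widehat f_i\widehat A$. Then $|\widehat f_0-f_0|\preceq\lambda$ and
\[
\|\widehat f_{i+1}-f_{i+1}\|_1\le\|\widehat f_i-f_i\|_1\int|\widehat A(w)|\,dw+\|f_{i+1}-f_i\widehat A\|_1 .
\]
After $J$ steps, $\|\widehat f_J-f_J\|_1\preceq\lambda$. The first coordinates of $\widehat f_J$ and $f_J$ are $\widehat f$ and the density of $P^{J\ell}$. Taking $\zeta$ small and applying Lemma \ref{l:fore} proves the risk bound.

\emph{Cost.} Since $a_j\le1$, every prefix of a dictionary element also meets the threshold, so the dictionaries can be enumerated by depth-first search. Up to logarithmic factors, the averages take $\preceq n^{1+\eps/4}$ operations. The remaining linear algebra takes $\preceq n^{\eps/4}$, again up to logarithmic factors. For small $\zeta$ the total is $O(n^{1+\eps})$. \hfill$\square$

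\bigskip
\noindent{\bf Proof of Proposition \ref{p:lower}.}
(i) With a one-point latent space the data are i.i.d., (A1) and (A2) are trivial, and forecasting is density estimation. The first bound is then the classical consequence of Assouad's lemma, with bumps of width $h\asymp n^{-1/(2\beta+p)}$ and height $h^\beta$ (Devroye and Lugosi, 2001). The second follows by comparing the variances $1$ and $1+n^{-1/2}$.

(ii) For an integer $d$ and $\omega:\{\pm1\}^d\to\{\pm1\}$, let $X_t=Y_{t-d+1:t}$ and
\[
P(Y_{t+1}=1\mid Y_{-\infty:t})=\{1+\tau\omega(X_t)\}/2,\qquad\tau=2^{-ad}.
\]
The class consists of these stationary chains for all $d$ with $d\tau\le\min(\tau^{1/2},1/10)$.

Couple two copies started from different pasts so that each step disagrees with conditional probability at most $\tau$. After $d$ consecutive agreements they agree forever. A disagreement at or after time $t$ therefore has probability at most $(d\tau)^{\lceil t/d\rceil}\le2^{-at/2}$. The forgetting error is zero for $t\ge d$, and at most $2\tau\le2\cdot2^{-at}$ otherwise. So (A2) holds with $M=2$ and $c=(a\log2)/2$. Condition (A3$_\beta$) is trivial.

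Take $d=\lceil\log_2(8n)\rceil$ and a uniform prior on $\omega$. For $t<n$, the event $X_t=X_n$ prescribes each of the last $d$ symbols in terms of earlier ones. Its probability is at most $\{(1+\tau)/2\}^d\le2^{1-d}$. Hence, with probability at least $3/4$, the context $X_n$ has not appeared earlier in the sample. In that case, flipping $\omega(X_n)$ changes the likelihood only through the stationary probability of the first $d$ symbols. That changes by a factor of at most $\{(1+\tau)/(1-\tau)\}^d\le2$. Each sign of $\omega(X_n)$ thus has posterior probability at least $1/3$. The two predictive laws are $2\tau$ apart, so the Bayes risk is at least $\frac34\cdot\frac13\cdot2\tau\ge\frac12(16n)^{-a}$. \hfill$\square$

\bigskip
\noindent{\bf Proof of Proposition \ref{p:crit}.}
By (\ref{e:drift}), $KV\le V/2+C$. Positivity and continuity of the density give a one-step minorization on every sublevel set of $V$. Under these two conditions, Harris' theorem (Hairer and Mattingly, 2011) gives a unique invariant law $\pi$, with $\pi(V)<\infty$ and $\|P(X_t\in\cdot\mid X_0=x)-\pi\|\le CV(x)e^{-ct}$. This implies the mixing part of (A2).

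The map $x\mapsto K(x;\cdot)$ is continuous in total variation by Scheff\'e's lemma. It is continuous in $\|\cdot\|_V$ by (\ref{e:drift}) and H\"older's inequality. Hence $K(x;\cdot)/V(x)$ ranges over a compact set when $V(x)\le r$, and has norm at most $Mr^{-\theta}$ otherwise. This proves (A1).

For forgetting, let $X'_{0:t}$ be a conditionally independent copy of $X_{0:t}$ given $Y_{1:t}$. By the Markov property and Jensen's inequality, the forgetting error is at most
\begin{equation}\label{e:pair}
\|\operatorname{Law}(X_0,Y_{1:t},X_t)-\operatorname{Law}(X_0,Y_{1:t},X'_t)\|.
\end{equation}
Call step $s$ \emph{regular} if $|Y_s|\le r$ and $\log V\le r$ at all of $X_{s-1},X_s,X'_{s-1},X'_s$. On the corresponding compact set, $0<k_-\le k\le k_+$. Given the paths, mark each regular step independently with probability
\[
\frac{k_-^2}{k(X_{s-1},Y_s,X_s)\,k(X'_{s-1},Y_s,X'_s)}\ge\frac{k_-^2}{k_+^2}.
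\]
In the joint density, a marked step contributes the constant $k_-^2$ times the indicator of regularity. Exchanging $X_{s:t}$ and $X'_{s:t}$ at the first marked step $s$ therefore preserves the joint law. So (\ref{e:pair}) is at most twice the probability that no step is marked.

Iterating (\ref{e:drift}) gives $E\exp\{\theta\sum_{s=1}^t(|Y_s|+\log V(X_s))\}\le\pi(V)M^t$. Thus more than $t/8$ of the summands exceed $r$ with probability at most $\pi(V)(Me^{-\theta r/8})^t$. This is exponentially small for large $r$. The same holds for $X'$, since $(X',Y)$ has the law of $(X,Y)$. Outside these two events at least $t/2-1$ steps are regular, so the probability of no mark is exponentially small. \hfill$\square$

\bigskip
\noindent{\bf Proof of Corollary \ref{c:sv}.}
We verify (\ref{e:drift}) and (A3$_\beta$). The densities are positive and continuous in all cases. Write $u=\log|R_t|$.

In (a), take $\X=(0,\infty)$ and $V(z)=e^{sz}+z^{-s}$. The Poisson mixture gives
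\[
E(e^{sZ_1}\mid Z_0=z)=(1-s/\alpha)^{-\nu/2}\exp\{\rho sz/(1-s/\alpha)\},
\]
and the conditional negative moments of order less than $\nu/2$ are bounded in $z$. Choose $0<s<\min\{\nu/2,\alpha(1-\rho)\}$. For small $\theta$ we then have
\[
E\big[e^{\theta|\log Z_1|/2}V(Z_1)^{1+\theta}\mid Z_0=z\big]\le CV(z)^{1-\theta}.
\]
Given $Z_1=z'$, the density of $u$ is a translate of $\sqrt{2/\pi}\exp(u-e^{2u}/2)$. It and each of its derivatives are bounded by $Ce^{-|u+(\log z')/2|}\le Ce^{\theta|\log z'|/2}e^{-\theta|u|}$. These bounds give both conditions.

In (b), take $V(x)=e^{|x|}$. For small $\theta$, the left side of (\ref{e:drift}) is at most $Ce^{\theta|h(x)|+(1+\theta)|g(x)|}\le CV(x)^{1-\theta}$. With $\xi=\pm e^{u-h(x)}$, the density $k$ equals $|\xi|$ times the Gaussian density at $(\xi,x'-g(x))$. Each derivative in $u$ multiplies it by a polynomial in these variables. The integral in (A3$_\beta$) is therefore at most
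\[
Ce^{|g(x)|}|\xi|e^{-\xi^2/C}\le Ce^{|g(x)|+\theta|h(x)|}e^{-\theta|u|}\le CV(x)e^{-\theta|u|}.
\]

Under the hypothesis of (ii), $k$ is the latent transition density times a translate of the innovation density. The same bounds hold for derivatives up to order $\beta$, with a smaller $\theta$. Proposition \ref{p:crit} and Theorems \ref{t:rate} and \ref{t:fast} now give the rates for the predictive law.

Finally, in (i),
\[
E(\log\sigma_{n+1}\mid R_{-\infty:n})=E(\log|R_{n+1}|\mid R_{-\infty:n})-E\log|\xi_1|,
\]
and the last term is a known constant. Estimate the first term by the mean under $\widehat q$ of $\log|R_{n+1}|$, truncated at $\pm\theta^{-1}\log n$. Since $Ee^{\theta|u|}<\infty$, the mean absolute error is at most $C\mathcal R_n(\widehat q)\log n+C/n$. The logarithm is absorbed by decreasing $\eps$. \hfill$\square$

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
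\item Alpert, B.K. (1993). A class of bases in $L^2$ for the sparse representation of integral operators. \emph{SIAM J. Math. Anal.} 24, 246--262.
\item Balle, B., Quattoni, A. and Carreras, X. (2012). Local loss optimization in operator models: a new insight into spectral learning. arXiv:1206.6393.
\item Blackwell, D. and Koopmans, L. (1957). On the identifiability problem for functions of finite Markov chains. \emph{Ann. Math. Statist.} 28, 1011--1015.
\item De Castro, Y., Gassiat, \'E. and Lacour, C. (2016). Minimax adaptive estimation of nonparametric hidden Markov models. \emph{J. Mach. Learn. Res.} 17.
\item Devroye, L. and Lugosi, G. (2001). \emph{Combinatorial Methods in Density Estimation}. Springer.
\item Douc, R., Fort, G., Moulines, E. and Priouret, P. (2009). Forgetting the initial distribution for hidden Markov models. \emph{Stochastic Process. Appl.} 119, 1235--1256.
\item Fan, J. (1991). On the optimal rates of convergence for nonparametric deconvolution problems. \emph{Ann. Statist.} 19, 1257--1272.
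\item Fanizza, M., Galke, N., Lumbreras, J., Rouz\'e, C. and Winter, A. (2023). Learning finitely correlated states: stability of the spectral reconstruction. arXiv:2312.07516.
\item Ghosal, S. and van der Vaart, A.W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. \emph{Ann. Statist.} 29, 1233--1263.
\item Hairer, M. and Mattingly, J.C. (2011). Yet another look at Harris' ergodic theorem for Markov chains. \emph{Progr. Probab.} 63, 109--117.
\item Han, Y., Jiang, T. and Wu, Y. (2024). Prediction from compression for models with infinite memory, with applications to hidden Markov and renewal processes. arXiv:2404.15454.
\item Hsu, D., Kakade, S.M. and Zhang, T. (2012). A spectral algorithm for learning hidden Markov models. \emph{J. Comput. System Sci.} 78, 1460--1480.
\item Jaeger, H. (2000). Observable operator models for discrete stochastic time series. \emph{Neural Comput.} 12, 1371--1398.
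\item Kandasamy, K., Al-Shedivat, M. and Xing, E.P. (2016). Learning HMMs with nonparametric emissions via spectral decompositions of continuous matrices. arXiv:1609.06390.
\item Kim, S., Shephard, N. and Chib, S. (1998). Stochastic volatility: likelihood inference and comparison with ARCH models. \emph{Rev. Econ. Stud.} 65, 361--393.
\item Kleptsyna, M.L. and Veretennikov, A.Yu. (2008). On discrete time ergodic filters with wrong initial data. \emph{Probab. Theory Related Fields} 141, 411--444.
\item Lacour, C. (2008). Adaptive estimation of the transition density of a particular hidden Markov chain. \emph{J. Multivariate Anal.} 99, 787--814.
\item Le Cam, L. (1986). \emph{Asymptotic Methods in Statistical Decision Theory}. Springer.
\item Le\'on-Gonz\'alez, R. and Majoni, B. (2023). Exact likelihood for inverse gamma stochastic volatility models. GRIPS Discussion Paper 23-7.
\item Park, S. and Tu, S. (2026). Short-context prediction in continuous-state dynamical systems. arXiv:2612.21956.
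\item Sharan, V., Kakade, S., Liang, P. and Valiant, G. (2018). Prediction with a short memory. \emph{Proc. STOC}. arXiv:1612.02526.
\item Song, L., Boots, B., Siddiqi, S.M., Gordon, G. and Smola, A. (2010). Hilbert space embeddings of hidden Markov models. \emph{Proc. ICML}, 991--998.
\item Sundararajan, R.R. and Barreto-Souza, W. (2021). Student-t stochastic volatility model with composite likelihood EM-algorithm. arXiv:2105.13081.
\item Taylor, S.J. (1986). \emph{Modelling Financial Time Series}. Wiley.
\item van Es, B., Spreij, P. and van Zanten, H. (2003). Nonparametric volatility density estimation. \emph{Bernoulli} 9, 451--465.
\item Winther, R. (1980). Some superlinear convergence results for the conjugate gradient method. \emph{SIAM J. Numer. Anal.} 17, 14--17.
\end{list}
\end{document}
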